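\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\title{Hurewicz-like tests for Borel constraint problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Ana}{{\it\Sigma}^{1}_{1}}
\newcommand{\Ca}{{\it\Pi}^{1}_{1}}
\newcommand{\Borel}{{\it\Delta}^{1}_{1}}
\newcommand{\ana}{{\bf\Sigma}^{1}_{1}}
\newcommand{\ca}{{\bf\Pi}^{1}_{1}}
\newcommand{\pca}{{\bf\Sigma}^{1}_{2}}
\newcommand{\D}{{\bf D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\A}{{\cal A}}
\newcommand{\CSP}{\mbox{\rm CSP}_B}
\newcommand{\cat}{{}^\frown}
\newcommand{\nota}{\bigskip\noindent{\bf Notation.}\ }
\newenvironment{pf}[1][Proof]{\noindent{\bf #1.}\ }{\hfill$\square$\bigskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\maketitle

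\noindent{\bf Abstract.} Let $\D$ be a finite relational structure. We study the Borel structures having a Borel homomorphism into $\D$. We prove that the set of their codes is either $\ca$ or $\pca$-complete, and that a decidable combinatorial property of $\D$ determines the case. In the first case we give tests, in the style of the $\mathbb{G}_0$-dichotomy, recognizing the structures without such a homomorphism. In the second case no such tests exist. The dividing line is not bounded width.

\bigskip\noindent{\it 2020 Mathematics Subject Classification.} Primary: 03E15, Secondary: 08A70, 05D10

\noindent{\it Keywords and phrases.} Borel homomorphism, dichotomy, constraint satisfaction, potential complexity, projective complexity

\section{Introduction}

Our notation follows [K] for classical descriptive set theory, and [M] for the effective theory. Many dichotomies about Borel relations are statements about homomorphisms: either a given structure has a Borel homomorphism into a fixed target, or some concrete example, called a test, has a continuous homomorphism into it. In the Kechris-Solecki-Todor\v cevi\'c theorem [K-S-T], the target is the complete graph on $\omega$ and the test is $\mathbb{G}_0$. Lecomte's theorem on potential Wadge classes [L] has the same form. Indeed, let $\bf\Gamma$ be a non self-dual Wadge class of Borel sets. An analytic subset $A_0$ of a product is separable from another one $A_1$ by a potentially $\bf\Gamma$ set exactly when a product of Borel maps sends $A_0$ into a fixed $\bf\Gamma$ set, obtained from a universal one, and $A_1$ into its complement.

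In the introduction of [L], Lecomte asks what these dichotomies have in common. He observes that their first alternative amounts to the emptiness of a $\Ana$ set, and his Theorem 1.9 exhibits this set for the potential Wadge classes. Such a description does not exist for all targets. It exists for the complete graph on two vertices [C-M-S-V], but Todor\v cevi\'c and Vidny\'anszky proved that Borel $3$-colorability is $\pca$-complete [To-V]. So one would like to know which targets have tests. We answer this question for all the finite targets.

\begin{defi} A {\em template} is a structure $\D$ with a finite nonempty domain $D$ and finitely many relations $Q^\D$, of positive arities. An {\em instance} is a structure $X$ with the same signature. The elements of $X$ are its {\em variables}, and the tuples in the relations $Q^X$ are its {\em constraints}. A {\em solution} of $X$ is a homomorphism from $X$ into $\D$.

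An instance is {\em analytic} (resp., {\em Borel}) if its domain is a Polish space and its relations are analytic (resp., Borel). We denote by $\CSP(\D)$ the set of codes of the Borel instances on $\omega^\omega$ having a Borel solution.\end{defi}

The set $\CSP(\D)$ is $\pca$. In the language of [L], the Borel solutions are the potentially continuous ones. We also allow instances on Borel subsets of Polish spaces, the other points being in no constraint.

For finite instances, the existence of a solution is either decidable in polynomial time or NP-complete, by the theorem of Bulatov [Bu] and Zhuk [Z1]. The search for a descriptive counterpart was started by Thornton [Th]. He proved that $\CSP(\D)$ is $\pca$-complete if $\D$ has no Taylor polymorphism, and $\ca$ if $\D$ has width one or a dual discriminator polymorphism. Greb\'\i k and Vidny\'anszky [Gr-V] proved that the problem of linear equations over a finite field is $\pca$-complete. What remained was the class of templates of {\em bounded width}, those whose finite instances can be solved by local consistency checking [Ba-Ko]. This made bounded width a natural candidate for the dividing line. The correct invariant turns out to be the following.

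\begin{defi} (a) A {\em multisolution} of an instance $X$ is a map $P$, from $X$ into the set of nonempty subsets of $D$, such that for each $(x_1,\ldots ,x_k)\in Q^X$ and each $j$, the $j$-th projection of $Q^\D\cap\prod_{i}P(x_i)$ is $P(x_j)$.

\smallskip\noindent (b) Let $Y$ be a finite instance. We set $A_0(y):=D$, and
$$A_{s+1}(y):=\{a\in D\mid\mbox{there is a multisolution }P\subseteq A_s\mbox{ with }P(y)=\{a\}\},$$
the inclusion being pointwise. We say that $Y$ {\em survives $r$ rounds} if it has a multisolution $P\subseteq A_r$.

\smallskip\noindent (c) The {\em depth} of $\D$ is the least integer $r$ such that each finite instance surviving $r$ rounds has a solution. It is infinite if there is no such $r$.\end{defi}

Multisolutions are the families of sets produced by arc consistency, and (b) is the singleton arc consistency algorithm, run in parallel rounds (see [Bo-C], [C-D-G]). Depth zero is width one. Our main result is the following.

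\begin{thm} Let $\D$ be a template. Then exactly one of the following holds:

\smallskip\noindent (a) The depth of $\D$ is finite, and $\CSP(\D)$ is $\ca$.

\smallskip\noindent (b) The depth of $\D$ is infinite, and $\CSP(\D)$ is $\pca$-complete.\end{thm}

In Definition 3.1 we associate with $\D$ and each integer $r$ a family of {\em tests of height $r$}. These are acyclic instances on locally compact Polish spaces, built from finite forests in the way $\mathbb{G}_0$ is built from finite trees. They are parametrized by a Borel set.

\begin{thm} (1) Assume that $\D$ has finite depth $r$, and let $X$ be an analytic instance. Then exactly one of the following holds:

\smallskip\noindent (a) The instance $X$ has a Borel solution.

\smallskip\noindent (b) There is a continuous homomorphism from a test of height $r$ into $X$.

\smallskip\noindent (2) Assume that $\D$ has infinite depth. Then there is no $\pca$ set $\cal B$ of codes of Borel instances such that the Borel instances without a Borel solution are exactly those into which some member of $\cal B$ has a Borel homomorphism.\end{thm}

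The first part comes from an effective statement, parallel to Theorem 1.9 in [L]. So the common point noticed there is present whenever the target is finite and a dichotomy of this kind exists.

\begin{thm} Assume that $\D$ has finite depth $r$, and let $X$ be an instance on $\omega^\omega$ with $\Ana$ relations. Then there is a $\Ana$ subset $R$ of $\omega^\omega$ such that the following are equivalent:

\smallskip\noindent (a) The instance $X$ has no Borel solution.

\smallskip\noindent (b) The instance $X$ has no $\Borel$ solution.

\smallskip\noindent (c) $R\neq\emptyset$.

\smallskip\noindent (d) There is a continuous homomorphism from a test of height $r$ into $X$.\end{thm}

Our last result locates the dividing line. To our knowledge, no template of bounded width was known to be $\pca$-complete.

\begin{thm} (1) If the depth of $\D$ is finite, then it is less than $2^{2^{|D|}}$. Moreover, one can decide from $\D$ which case of Theorem 1.3 holds.

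\smallskip\noindent (2) There is a template of bounded width, with three elements, whose depth is infinite.\end{thm}

The proofs use a Borel instance $\F_L$ attached to each countable linear order $L$. It describes the ways of surviving $L$ rounds. For a template of bounded width, a descending sequence in $L$ produces a Borel solution of $\F_L$. The main point is Theorem 4.1: if $L$ is a well-order and $\F_L$ has a Borel solution, then the depth is finite.

In Section 2, we define the $\F_L$'s and use Ramsey theory to find Borel solutions. In Section 3, we define the tests and prove Theorem 1.5. In Section 4, we study $\F_L$ when $L$ is a well-order. In Section 5, we prove Theorems 1.3 and 1.4. Section 6 contains the proof of Theorem 1.6.

\section{Forests and certificates}

\noindent{\bf Notation.} If $B$ is a finite set, then $\Pp(B)$ is the set of {\em nonempty} subsets of $B$. Let $\bf\Lambda$ be the structure on $\Pp(D)$ in which $(C_1,\ldots ,C_k)$ satisfies $Q$ when $Q^\D\cap\prod_iC_i$ projects onto each $C_j$. The multisolutions are the homomorphisms into $\bf\Lambda$.

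The pointwise union of a nonempty family of multisolutions is a multisolution. If $J$ is a nonempty set of solutions of an instance $Z$, then $z\mapsto J(z):=\{\rho(z)\mid\rho\in J\}$ is a multisolution of $Z$.

The incidence multigraph of an instance joins each constraint to its variables, with one edge for each position. A {\em forest} is a finite instance whose incidence multigraph has no cycle. A {\em forest over $X$} is a forest $Z$ with a homomorphism $\pi:Z\to X$. If $A$ maps $X$ into the subsets of $D$, then $Z[A]$ is the set of solutions $\rho$ of $Z$ with $\rho(z)\in A(\pi(z))$ for each $z$. The next lemma is the usual description of arc consistency (see [F-V]).

\begin{lem} (a) If $P$ is a multisolution of $X$ and $Z$ is a forest over $X$, then $Z[P](z)=P(\pi(z))$ for each $z\in Z$.

\smallskip\noindent (b) There is a multisolution $P\subseteq A$ if and only if $Z[A]\neq\emptyset$ for each forest $Z$ over $X$.\end{lem}

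\begin{pf} (a) Give to $z$ any value in $P(\pi(z))$, and extend along the forest, one constraint at a time. Each new constraint has only one variable with a value, so the extension is possible. We treat the other components in the same way.

(b) One implication comes from (a). For the other one, fix $x\in X$. The nonempty sets $Z[A](z)$, where $\pi(z)=x$, are closed under intersections, since we can glue two forests at one variable. Let $P(x)=Z_x[A](z_x)$ be the least of them. If $(x_1,\ldots ,x_k)\in Q^X$, then we attach disjoint copies of the $Z_{x_i}$'s, at the $z_{x_i}$'s, to one constraint on $k$ distinct variables. This is a forest over $X$. By minimality, $P(x_j)$ is contained in the $j$-th projection of $Q^\D\cap\prod_iP(x_i)$.\end{pf}

\noindent{\bf Notation.} If $w$ is a word with letters in $\Pp(D)$, then $U(w)$ is the union of its letters, and $S(w)$ is the set of $a\in D$ such that $\{a\}$ is a letter of $w$. Similarly, $S(\A):=\{a\in D\mid\{a\}\in\A\}$ if $\A\subseteq\Pp(D)$.

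\begin{defi} (a) We denote by $\F_*$ the substructure of ${\bf\Lambda}^\omega$ made of the words $w$ with $U(w)=S(w)$.

\smallskip\noindent (b) Let $L$ be a countable linear order. A {\em certificate} on $L$ is a family $(w_i)_{i\in L}$ of elements of $\Pp(D)^\omega$ such that $U(w_j)\subseteq S(w_i)$ whenever $i<j$. The word $w_i$ is its {\em level} $i$. We denote by $\F_L$ the substructure of ${\bf\Lambda}^{L\times\omega}$ made of the certificates.\end{defi}

These are Borel instances. Finite analogs of $\F_*$ appear in [C-D-G], and Ramsey theory for words is applied to singleton algorithms in [Z2].

A surjection $f:N\to m$ between integers is {\em rigid} if $\min f^{-1}(i)$ increases with $i$. The following is the theorem of [G-R], applied once for each $m$.

\begin{thm} (Graham-Rothschild) Let $k,c\geq 1$ be integers. Then there is $N$ with the following property. If the rigid surjections from $N$ onto the integers $m\leq k$ are colored with $c$ colors, then there is a rigid $g:N\to k$ such that the color of $f\circ g$, for $f:k\to m$ rigid, depends only on $m$.\end{thm}

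The {\em pattern} of a word over a finite alphabet is the list of its distinct letters, in the order of their first occurrences.

\begin{lem} Let $\bf M$ be a finite instance, and $\cal G$ a family of subsets of $\bf M$. For $1\leq N\leq\omega$, let $W_N$ be the substructure of ${\bf M}^N$ made of the words whose set of letters is in $\cal G$. Assume that $W_N$ has a solution for each finite $N$. Then $W_\omega$ has a solution depending only on the pattern.\end{lem}

\begin{pf} Let $k$ bound the size of $\bf M$ and of its relations. Let $N$ be large, and $h$ a solution of $W_N$. We color a rigid $f:N\to m$ by the map $\lambda\mapsto h(\lambda\circ f)$, defined on the injective words $\lambda$ of length $m$ whose set of letters is in $\cal G$. The number of colors does not depend on $N$, so Theorem 2.3 gives $g$. Each $u\in W_k$ is of the form $\lambda\circ f$, where $\lambda$ is the pattern of $u$ and $f$ is rigid. Thus $h(u\circ g)$ depends only on $\lambda$. We denote it by $\varphi(\lambda)$.

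Let $(w^1,\ldots ,w^l)\in Q^{W_\omega}$. We list the distinct columns $(w^1(n),\ldots ,w^l(n))$ in the order of their first occurrences, and repeat the last one until we have $k$ columns. This gives $(u^1,\ldots ,u^l)\in Q^{W_k}$ such that $u^j$ and $w^j$ have the same pattern $\lambda^j$. As $(u^j\circ g)_j\in Q^{W_N}$, we get $(\varphi(\lambda^j))_j\in Q^\D$.\end{pf}

We say that $\D$ is {\em singleton-solvable} if each finite instance surviving all the rounds has a solution. In the next result, a certificate on $r+1$ is viewed as a word over the alphabet ${\bf\Lambda}^{r+1}$.

\begin{cor} (a) The depth of $\D$ is at most $r$ if and only if $\F_{r+1}$ has a solution depending only on the pattern.

\smallskip\noindent (b) If $\D$ is singleton-solvable, then $\F_*$ has a solution depending only on the pattern.

\smallskip\noindent (c) A finite instance surviving all the rounds has a homomorphism into each $\F_L$.\end{cor}

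\begin{pf} (a) Being a certificate depends only on the set of letters. In the corresponding finite instance $W_N$, the maps $w\mapsto w_i(n)$ are multisolutions, and they are contained in $A_i$, by induction on $i\leq r$. So $W_N$ survives $r$ rounds, and Lemma 2.4 applies if the depth is at most $r$.

Conversely, assume that $Y$ survives $r$ rounds. For $i\leq r$, let $(P_{i,n})_{n\in\omega}$ enumerate, with repetitions, the multisolutions contained in $A_i$. As $(A_s)$ is non-increasing, $y\mapsto(P_{i,n}(y))_{i,n}$ is a homomorphism into $\F_{r+1}$.

(b) Here the maps $w\mapsto w(n)$ on $W_N$ are contained in all the $A_s$'s, by induction on $s$, and we apply Lemma 2.4 again.

(c) Choose $s$ with $A_s=A_{s+1}$, and put on each level the same enumeration of the multisolutions contained in $A_s$.\end{pf}

\section{The proof of Theorem 1.5}

\subsection{The tests}

A {\em marked forest} of height $r$ is a forest $Z$ with a set $m(z)\subseteq\{1,\ldots ,r\}\times D$ of {\em marks} for each variable $z$. A solution $\rho$ of $Z$ is {\em $s$-correct} if $(s,\rho(z))\notin m(z)$ for each $z$. In particular, each solution is $0$-correct.

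\begin{defi} A {\em scheme of height $r$} is a sequence $(Y_n)$ of marked forests of height $r$, together with a sequence $(K_n)$ of nonempty finite sets, satisfying the following conditions.

\smallskip\noindent (1) The forest $Y_0$ has no $r$-correct solution.

\smallskip\noindent (2) For each $n$, either $K_n$ is a singleton and $Y_{n+1}=Y_n\times K_n$ is a copy of $Y_n$, or there are $v\in Y_n$, $(s+1,a)\in m(v)$ and a marked forest $Z$ containing $K_n$ such that

\smallskip - $Z$ has no $s$-correct solution equal to $a$ on $K_n$,

\smallskip - $Y_{n+1}$ is obtained from the disjoint union of $Z$ and of the copies $Y_n\times\{k\}$, $k\in K_n$, by identifying each $(v,k)$ with $k$, all the marks being kept.

\smallskip\noindent In the second case we say that stage $n$ {\em treats} the mark $(s+1,a)$ at $v$.

\smallskip\noindent (3) If $y\in Y_n$ and $\mu\in m(y)$, then some stage $l\geq n$ treats $\mu$ at a {\em descendant} of $y$, i.e., at a variable of the form $(y,k_n,\ldots ,k_{l-1})$.

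\medskip We set $T_n:=Y_n\times\prod_{l\geq n}K_l$, and view $T_n$ as a clopen subset of $T_{n+1}$. The associated {\em test of height $r$} is the instance on $\bigcup_nT_n$ whose $Q$-constraints are the tuples $((y_1,t),\ldots ,(y_k,t))$, where $(y_1,\ldots ,y_k)\in Q^{Y_n}$ and $t\in\prod_{l\geq n}K_l$.\end{defi}

For $y\in Y_n$ we set $[y]:=\{y\}\times\prod_{l\geq n}K_l$. These compact open sets form a basis of the topology of the test.

\begin{lem} A test has no Baire measurable solution.\end{lem}

\begin{pf} Let $h$ be such a solution. We show by induction on $s$ that $h^{-1}(a)\cap[y]$ is meager if $(s,a)\in m(y)$. There is nothing to prove for $s=0$.

Assume that this fails for some $(s+1,a)\in m(y)$. Then $h^{-1}(a)$ is comeager in $[y']$ for some descendant $y'$ of $y$. As $y'$ inherits the mark, some stage $l$ treats it at a descendant $v$ of $y'$, with a forest $Z$. Note that $[k]\subseteq[v]\subseteq[y']$ if $k\in K_l$. So for comeager many $t\in\prod_{l'>l}K_{l'}$, the solution $z\mapsto h(z,t)$ of $Z$ is equal to $a$ on $K_l$, and is $s$-correct by induction assumption. This contradicts (2).

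Now $y\mapsto h(y,t)$ is an $r$-correct solution of $Y_0$ for comeager many $t$, which contradicts (1).\end{pf}

\subsection{The $\Ana$ sets}

Fix an instance $X$ on $\omega^\omega$ with $\Ana$ relations. A multisolution $P$ {\em avoids} $N\subseteq X\times D$ if $a\notin P(x)$ for each $(x,a)\in N$. We say that $N$ is {\em harmless} if some multisolution avoids it.

By Lemma 2.1, this means that each forest over $X$ has a solution $\rho$ avoiding $N$, in the sense that $(\pi(z),\rho(z))\notin N$ for each $z$. Thus harmlessness is $\Ca$ on $\Ana$, and is preserved by increasing unions. The next lemma is close to the treatment of width one in [Th].

\begin{lem} Each harmless $\Ana$ set $N$ is avoided by a $\Borel$ multisolution.\end{lem}

\begin{pf} If $M\subseteq X\times D$, then let $M'$ be the union of $M$ and of the set of pairs $(x_j,a)$ with the following property: for some constraint $(x_1,\ldots ,x_k)\in Q^X$, each $\vec d\in Q^\D$ with $d_j=a$ satisfies $(x_i,d_i)\in M$ for some $i$. A multisolution avoiding $M$ avoids $M'$, and $M'$ is $\Ana$ if $M$ is.

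The first reflection theorem and $\Borel$-selection give a $\Borel$ sequence $(M_n)$ of harmless sets with $N\subseteq M_0$ and $M_n'\subseteq M_{n+1}$. Its union $M$ is harmless, and $M'=M$. It remains to set $P(x):=\{a\mid(x,a)\notin M\}$.\end{pf}

\noindent{\bf Notation.} We set $N_0:=\emptyset$, and
$$(x,a)\notin N_{s+1}\ \Leftrightarrow\ \exists V\in\Borel(\omega^\omega)\ \ \big(x\in V\mbox{ and }N_s\cup(V\times(D\setminus\{a\}))\mbox{ is harmless}\big).$$
By induction, the $N_s$'s are $\Ana$. Let $R$ be the union of the ranges of the maps $\pi$, over the forests $(Z,\pi)$ over $X$ having no solution avoiding $N_r$. Then $R$ is $\Ana$, and $R$ is empty if and only if $N_r$ is harmless.

We will use the Gandy-Harrington topology, generated by the $\Ana$ sets, as in Section 4.2 of [L]. In each finite power of $\omega^\omega$, the set $\Omega$ of points $x$ with $\omega_1^x=\omega_1^{\rm CK}$ is $\Ana$ and meets each nonempty $\Ana$ set. This topology is Polish on $\Omega$, and makes the $\Ana$ subsets of $\Omega$ clopen. We fix a complete compatible metric on each of these spaces $\Omega$.

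\subsection{Proof of Theorem 1.5}

The implication (a) $\Rightarrow$ (b) is clear, and (d) $\Rightarrow$ (a) comes from Lemma 3.2.

\bigskip\noindent (b) $\Rightarrow$ (c) Assume that $N_r$ is harmless. We construct, by downward induction on $s\leq r$, a $\Borel$ sequence $(P_{s,n})_{n\in\omega}$ of multisolutions avoiding $N_s$. For $s=r$ we take a constant sequence, given by Lemma 3.3.

Assume that level $s+1$ is constructed. The $\Borel$ set $M:=\{(x,a)\mid\exists n\ a\in P_{s+1,n}(x)\}$ is disjoint from $N_{s+1}$. By Lemma 3.3, for each $(x,a)\in M$ there is a $\Borel$ multisolution $P$ avoiding $N_s$ with $P(x)=\{a\}$. This is a $\Ca$ property of $x$, $a$ and an integer coding $P$. By $\Borel$-selection and separation, some $\Borel$ set of codes of multisolutions avoiding $N_s$ contains a witness for each element of $M$. We let $(P_{s,n})_n$ enumerate the corresponding multisolutions.

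The map $x\mapsto(P_{s,n}(x))_{s\leq r,n\in\omega}$ is a $\Borel$ homomorphism from $X$ into $\F_{r+1}$. The solution of $\F_{r+1}$ given by Corollary 2.5.(a) is $\Borel$, since there are finitely many patterns. So $X$ has a $\Borel$ solution.

\bigskip\noindent (c) $\Rightarrow$ (d) We construct a scheme of height $r$, and nonempty $\Ana$ sets $H_n\subseteq\Omega\subseteq X^{Y_n}$, such that

\smallskip (i) each $g\in H_n$ is a homomorphism, and $(g(y),a)\in N_s$ if $(s,a)\in m(y)$,

\smallskip (ii) $g(\cdot,k)\in H_n$ if $g\in H_{n+1}$ and $k\in K_n$,

\smallskip (iii) if $n\leq l$ and $(k_n,\ldots ,k_{l-1})\in\prod_{n\leq i<l}K_i$, then $\{g(\cdot,k_n,\ldots ,k_{l-1})\mid g\in H_l\}$ has diameter at most $2^{-l}$.

\medskip\noindent $\bullet$ This is enough. Indeed, if $t\in\prod_{l\geq n}K_l$, then the sets in (iii) associated with the initial segments of $t$ form a non-increasing sequence of nonempty clopen subsets of $\Omega$. Their intersection is a point $g_t$ of $H_n$, depending continuously on $t$. By continuity of the projections, the formula $f(y,t):=g_t(y)$ is compatible with the inclusions $T_n\subseteq T_{n+1}$. By (i), it defines a continuous homomorphism from the test into $X$.

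\medskip\noindent $\bullet$ Let us do the construction. The maps in (iii) are continuous for the Gandy-Harrington topologies, and there are finitely many of them at each stage. So (iii) and the inclusion in $\Omega$ can be obtained by shrinking any nonempty $\Ana$ set satisfying (i) and (ii).

As $R\neq\emptyset$, there is a forest $(Y_0,\pi)$ over $X$ with no solution avoiding $N_r$. We give to $y$ the marks $(r,a)$ with $(\pi(y),a)\in N_r$. Then $\pi$ satisfies (i), and $Y_0$ has no $r$-correct solution.

Each stage creates finitely many pairs $(y,\mu)$ with $\mu\in m(y)$. We treat these pairs in the order of their creation, which ensures Condition (3). If no pair is waiting, then we just copy $Y_n$. So assume that we have to treat $(s+1,a)$ at some $v\in Y_n$. The set $V:=\{g(v)\mid g\in H_n\}$ is nonempty and $\Ana$, and $V\times\{a\}\subseteq N_{s+1}$.

The set $N_s\cup(V\times(D\setminus\{a\}))$ is not harmless. Otherwise, the first reflection theorem would give a $\Borel$ superset of $V$ with the same property, contradicting the definition of $N_{s+1}$. Let $(Z,\pi)$ be a forest over $X$ with no solution avoiding this set. Adding an isolated variable if necessary, we may assume that $K_n:=\pi^{-1}(V)$ is not empty. We give to $z\in Z$ the marks $(s,b)$ with $(\pi(z),b)\in N_s$. Then $Z$ has no $s$-correct solution equal to $a$ on $K_n$, and this defines $Y_{n+1}$.

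For each $k\in K_n$, choose $g_k\in H_n$ with $g_k(v)=\pi(k)$. The union of $\pi$ and of the $g_k$'s satisfies (i) and (ii). So these conditions define a nonempty $\Ana$ set, which we shrink to get $H_{n+1}$.\hfill$\square$

\section{Some complicated instances}

This section is devoted to the following result. No assumption is made on $\D$.

\begin{thm} Let $1\leq\alpha<\omega_1$. If $\F_\alpha$ has a Borel solution, then the depth of $\D$ is less than $2^{2^{|D|}}$.\end{thm}

We first isolate the situations that can occur after arbitrarily many rounds. We then show, by induction on $\gamma\leq\alpha$, that a Borel solution generically obeys the conclusion drawn in each of these situations, even if the certificate delays it until level $\gamma$.

\subsection{The recurrent families}

A subset of $D$ is {\em definable} if it is the set of values taken at some variable by the solutions of some finite instance. A {\em listed instance} is a finite instance $Y$ with a map $A_0$ from $Y$ into the definable sets. The constant map with value $D$ is an example. We define the $A_s$'s from $A_0$ as in Definition 1.2, and we set
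$$\A_s(y):=\{P(y)\mid P\subseteq A_s\mbox{ is a multisolution of }Y\}.$$
This family is closed under nonempty unions, and $S(\A_s(y))=A_{s+1}(y)$.

\begin{lem} Let $Y$ be a listed instance, and $x\in Y$.

\smallskip\noindent (a) If $a\notin A_{s+1}(x)$, then there is a forest $Z$ over $Y$ such that no element of $Z[A_s]$ is equal to $a$ on $\pi^{-1}(x)$.

\smallskip\noindent (b) The set $A_s(x)$ is definable.\end{lem}

\begin{pf} (a) We apply Lemma 2.1.(b) to $A_s$, with $A_s(x)$ replaced with $A_s(x)\cap\{a\}$.

(b) We argue by induction on $s$. Take the disjoint union of one forest given by (a) for each $a\notin A_{s+1}(x)$, and of an isolated variable over $x$. Attach to each variable $z$ an instance defining $A_s(\pi(z))$. Then identify all the variables of the forests lying over $x$. At the resulting variable, no solution takes a value outside $A_{s+1}(x)$. Each value in $A_{s+1}(x)$ is taken, by Lemma 2.1.(a).\end{pf}

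\noindent{\bf Notation.} Let $\mathfrak{A}_s$ be the set of all the families $\A_s(y)$, for all the listed instances. By Lemma 4.2.(b), $A_1$ can be used as a new $A_0$, so that $\mathfrak{A}_{s+1}\subseteq\mathfrak{A}_s$. As $\Pp(D)$ has fewer than $2^{2^{|D|}}$ subsets, there is $s_0<2^{2^{|D|}}$ such that
$$\mathfrak{A}:=\mathfrak{A}_{s_0}=\mathfrak{A}_{s_0+1}.$$

\subsection{The transfinite induction}

Fix a Borel solution $h$ of $\F_\alpha$. For $\gamma\leq\alpha$ and $B\in\Pp(D)$, we consider the compact metrizable space $\Pi_\gamma(B):=\Pp(B)^{\gamma\times\omega}$. A {\em tail at $\gamma$} is a certificate on the interval $[\gamma,\alpha)$. In particular, there is exactly one tail at $\alpha$, the empty one.

Let $f$ be a tail at $\gamma$ whose letters are contained in $B$. For comeager many $p\in\Pi_\gamma(B)$, each level of $p$ contains all the singletons of $B$, and then $p\cat f\in\F_\alpha$. We say that $f$ is {\em good for $(\A,B)$} if
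$$h(p\cat f)\in S(\A)\mbox{ for comeager many }p\in\Pi_\gamma(B).$$

We will repeatedly use the following fact. A product of surjections between finite discrete spaces is continuous and open, so that pre-images of comeager sets under it are comeager.

\begin{lem} The following statements hold, for $\gamma\leq\alpha$ and $\gamma<\alpha$ respectively.

\smallskip\noindent $(\Phi_\gamma)$ If $\A\in\mathfrak{A}$ and $B\in\A$, then each tail at $\gamma$ whose letters are contained in $B\cap S(\A)$ is good for $(\A,B)$.

\smallskip\noindent $(\Phi^+_\gamma)$ If $\A\in\mathfrak{A}$ and $B\in\A$, then each tail at $\gamma$ whose letters are contained in $B$, and whose letters of level $\gamma$ belong to $\A$, is good for $(\A,B)$.\end{lem}

\begin{pf} $\bullet$ We first prove $(\Phi_0)$. By Lemma 4.2.(b), $S(\A)$ is defined by some finite instance $Z$ at some variable $z_0$. For $b\in S(\A)$, choose a solution $\rho_b$ of $Z$ with $\rho_b(z_0)=b$. For $z\in Z$, let $f^z$ be obtained from the given tail $f$ by replacing each letter $C$ with $\{\rho_b(z)\mid b\in C\}$. Then $z\mapsto f^z$ is a homomorphism from $Z$ into $\F_\alpha$, and $f^{z_0}=f$. Thus $h(f)\in S(\A)$.

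\medskip\noindent $\bullet$ It remains to do the two following steps.

\smallskip {\bf Case 1.} Deduce $(\Phi^+_\gamma)$ from $(\Phi_\gamma)$.

\smallskip {\bf Case 2.} For $\gamma>0$, deduce $(\Phi_\gamma)$ from the $(\Phi^+_\delta)$'s with $\delta<\gamma$.

\smallskip\noindent We do them simultaneously, by contradiction. Let $\A,B,f$ be a counterexample. We set $s:=s_0+1$, and write $\A=\A_s(x)$ for some listed instance $Y$ and some $x\in Y$.

As $h$ is Borel, there are $a\notin S(\A)=A_{s+1}(x)$ and a nonempty basic open set $O\subseteq\Pi_\gamma(B)$ such that $h(p\cat f)=a$ for comeager many $p\in O$. The set $O$ prescribes finitely many letters. Let $(Z,\pi)$ be given by Lemma 4.2.(a), and $K:=\pi^{-1}(x)$. For $z\in Z$ we set $\A_z:=\A_{s-1}(\pi(z))$. Then $\A_z\in\mathfrak{A}$ and $S(\A_z)=A_s(\pi(z))$.

Our goal is to send $Z$ into $\F_\alpha$ in such a way that $h$ gives an element of $Z[A_s]$ equal to $a$ on $K$.

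\medskip\noindent $\bullet$ {\it Some sets of solutions of $Z$.} For $\varepsilon\in 2$, let $P^\varepsilon$ be the union of the multisolutions $P\subseteq A_{s-\varepsilon}$ of $Y$ with $P(x)\subseteq B$. As $B\in\A_s(x)$, these are multisolutions, $P^0\subseteq P^1$ and $P^0(x)=P^1(x)=B$. We set $J^\varepsilon:=Z[P^\varepsilon]$ and $B_z:=P^1(\pi(z))$. By Lemma 2.1.(a),
$$J^1(z)=B_z\in\A_z,\qquad J^0(z)\subseteq B_z\cap S(\A_z),\qquad J^0(k)=J^1(k)=B\mbox{ if }k\in K.$$

Let $C\in\Pp(B)$. As $B\subseteq A_s(x)$, each $b\in C$ is the only value at $x$ of some multisolution contained in $A_{s-1}$. The union of these multisolutions is a multisolution $P\subseteq P^1$ with $P(x)=C$. We set $J_C:=Z[P]$. Then
$$J_C\subseteq J^1,\qquad J_C(z)\in\A_z,\qquad J_C(k)=C\mbox{ if }k\in K.$$

\noindent $\bullet$ {\it The tails.} If $b\in B\cap S(\A)$, then some multisolution contained in $P^0$ has value $\{b\}$ at $x$. This gives $\rho_b\in J^0$ equal to $b$ on $K$. Let $C$ be a letter of $f$.

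If $C\subseteq S(\A)$, then we set $\hat C:=\{\rho_b\mid b\in C\}$. Otherwise, we are in Case 1 and $C$ occurs only on level $\gamma$, since the later letters are contained in $S(f_\gamma)\subseteq S(\A)$. Then $C\in\A$, and we set $\hat C:=Z[P]$, where $P\subseteq P^0$ is a multisolution with $P(x)=C$.

Let $f^z$ be obtained from $f$ by replacing each letter $C$ with $\hat C(z)$. Its letters are contained in $J^0(z)$, and $f^k=f$ if $k\in K$. Moreover, $f^z$ is a tail at $\gamma$. Indeed, let $\gamma\leq i<j$. Each element of $U(f^z_j)$ is of the form $\rho_b(z)$, with $b\in U(f_j)\subseteq S(f_i)$. So $\{b\}$ is a letter of $f_i$, and $\{\rho_b(z)\}$ is a letter of $f^z_i$.

\medskip\noindent $\bullet$ {\it The levels below $\gamma$.} We define families ${\cal J}_i\subseteq\Pp(J^1)$, for $i<\gamma$. In Case 1, we set ${\cal J}_i:=\Pp(J^1)$. In Case 2, we choose $\delta<\gamma$ such that $O$ prescribes no letter above level $\delta$, and we set
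$${\cal J}_i:=\left\{\begin{array}{ll}
\Pp(J^1)&\mbox{if }i<\delta,\\
\Pp(J^0)\cup\{J_C\mid C\in\Pp(B)\}&\mbox{if }i=\delta,\\
\Pp(J^0)&\mbox{if }\delta<i<\gamma.
\end{array}\right.$$
Let ${\cal X}:=\prod_{(i,n)\in\gamma\times\omega}{\cal J}_i$. For $q\in{\cal X}$ and $z\in Z$, we set $q^z(i,n):=q(i,n)(z)$.

Let $O'$ be the set of $q\in{\cal X}$ such that $q(i,n)=J_C$ whenever $O$ prescribes the letter $C$ at $(i,n)$. It is nonempty and open. If $k\in K$, then $q\mapsto q^k$ is a product of surjections from $\cal X$ onto $\Pi_\gamma(B)$, and it sends $O'$ into $O$. Thus
$$h(q^k\cat f^k)=a\mbox{ for each }k\in K\mbox{, for comeager many }q\in O'.\eqno(*)$$

\noindent{\bf Claim.} Let $z\in Z$. Then $q^z\cat f^z\in\F_\alpha$ and $h(q^z\cat f^z)\in A_s(\pi(z))$, for comeager many $q\in{\cal X}$.

\medskip In Case 1, $q\mapsto q^z$ is a product of surjections onto $\Pi_\gamma(B_z)$, and the letters of $f^z$ are contained in $B_z\cap S(\A_z)$. We apply $(\Phi_\gamma)$ to $\A_z$, $B_z$ and $f^z$.

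In Case 2, we write $q=q_0\cat q_1$, where $q_0$ consists of the levels below $\delta$. For comeager many $q_1$, each level of $q_1$ contains all the letters $\{\rho\}$ with $\rho\in J^0$. Fix such a $q_1$. The letters of $q_1^z\cat f^z$ above level $\delta$ are contained in $J^0(z)$, so that $q_1^z\cat f^z$ is a tail at $\delta$. All its letters are contained in $B_z$. Each of its letters of level $\delta$ is some $J_C(z)$ or a nonempty subset of $S(\A_z)$, and therefore belongs to $\A_z$. By $(\Phi^+_\delta)$, this tail is good for $(\A_z,B_z)$. As $q_0\mapsto q_0^z$ is a product of surjections onto $\Pi_\delta(B_z)$, the conclusion holds for comeager many $q_0$. It is a Borel condition on $q$, so the Kuratowski-Ulam theorem proves the claim.\hfill$\diamond$

\medskip Choose $q\in O'$ satisfying $(*)$, and the conclusion of the claim for each $z$. Each coordinate of $z\mapsto q^z\cat f^z$ is of the form $z\mapsto J(z)$, for some nonempty set $J$ of solutions of $Z$. So this map is a homomorphism into $\F_\alpha$. Its composition with $h$ is in $Z[A_s]$ and is equal to $a$ on $K$, which contradicts the choice of $Z$.\end{pf}

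\begin{pf}[Proof of Theorem 4.1] Let $Y$ be a finite instance, $s\geq s_0$, and $P\subseteq A_s$ a multisolution. We show that there is a multisolution contained in $A_{s+1}$.

For $y\in Y$, let $H(y)$ be the set of values that $h$ takes on a non meager subset of $\Pi_\alpha(P(y))$. It is not empty. As $\A_s(y)\in\mathfrak{A}$, the statement $(\Phi_\alpha)$ gives $H(y)\subseteq A_{s+1}(y)$.

Let us check that $H$ is a multisolution. Let $(y_1,\ldots ,y_k)\in Q^Y$, and $J:=Q^\D\cap\prod_iP(y_i)$. For $q\in\Pp(J)^{\alpha\times\omega}$, let $q^i$ be obtained by projecting each letter on the $i$-th coordinate. The map $q\mapsto q^i$ is a product of surjections onto $\Pi_\alpha(P(y_i))$. So for comeager many $q$, $(q^1,\ldots ,q^k)$ is a $Q$-constraint of $\F_\alpha$, and $h(q^i)\in H(y_i)$ for each $i$. If $a\in H(y_j)$, then $h(q^j)=a$ for non meager many $q$. Thus $a$ is the $j$-th coordinate of an element of $Q^\D\cap\prod_iH(y_i)$.

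Consequently, a finite instance surviving $s_0$ rounds survives all of them. By Corollary 2.5.(c), it has a homomorphism into $\F_\alpha$, and therefore a solution. So the depth is at most $s_0$.\end{pf}

\section{The proof of Theorems 1.3 and 1.4}

Let Tr be the space of nonempty trees on $\omega$. A {\em Borel family} of instances is a family $(X_T)_{T\in{\rm Tr}}$ of instances on a fixed standard Borel space, whose relations are Borel jointly in $T$ and the variables. The next lemma is a form of the general principle of [To-V] turning uniform $\ana$-hardness into $\pca$-hardness. We give a proof of the version that we need.

\begin{lem} Let $(X_T)$ be a Borel family of instances such that

\smallskip\noindent (1) $X_T$ has no Borel solution if $T$ is well-founded,

\smallskip\noindent (2) there is a Borel map $H$ such that $H(T,b,\cdot)$ is a solution of $X_T$ whenever $b\in[T]$.

\smallskip\noindent Then $\CSP(\D)$ is $\pca$-complete.\end{lem}

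\begin{pf} We may assume that the domain is $\omega^\omega$. Let $E\subseteq\omega^\omega$ be $\pca$. By relativization, we may assume that the family and $H$ are $\Borel$, and that there is a recursive map $(e,y)\mapsto U_{e,y}\in{\rm Tr}$ such that $e\in E$ if and only if $U_{e,y}$ is well-founded for some $y\in\omega^\omega$.

Let $(n,e,w)\mapsto T_n(e,w)\in{\rm Tr}$ be a recursive map such that $[T_n(e,w)]$ is the section at $(e,w)$ of the $n$-th ${\it\Pi}^0_1$ subset of $(\omega^\omega)^3$. The statement ``$X_{T_n(e,w)}$ has a $\Borel(e,w)$ solution'' is $\Ca$. So it is equivalent to the well-foundedness of a tree $V_n(e,w)$, depending recursively on $(n,e,w)$. By the recursion theorem, there is $n$ such that $[T_n(e,w)]$ is the set of codes of the pairs $(y,g)$, where $g:U_{e,y}\to V_n(e,w)$ is strictly increasing for inclusion. We fix this $n$ and omit it.

Let $X^e$ be the disjoint sum of the $X_{T(e,w)}$'s, for $w\in\omega^\omega$. A Borel code for $X^e$ can be computed continuously from $e$. It is enough to see that $X^e$ has a Borel solution if and only if $e\in E$.

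\medskip\noindent $\bullet$ Assume that $X^e$ has a Borel solution. It is $\Borel(w)$ for some $w$. Then $X_{T(e,w)}$ has a $\Borel(e,w)$ solution, so that $V(e,w)$ is well-founded. By (1), $T(e,w)$ has a branch $(y,g)$. The existence of $g$ shows that $U_{e,y}$ is well-founded, and $e\in E$.

\medskip\noindent $\bullet$ Assume that $U_{e,y}$ is well-founded, with rank $\xi$, and fix $w$. We claim that $X_{T(e,w)}$ has a $\Borel(e,y,w)$ solution. This is clear if $V(e,w)$ is well-founded.

Otherwise, for $\eta\leq\xi$, let $V^\eta$ be the set of nodes of $V(e,w)$ which are ill-founded or have rank at least $\eta$. As $\xi$ is recursive in $(e,y)$, this sequence of sets is $\Borel(e,y,w)$. Starting from the root, we define a strictly increasing $\Borel(e,y,w)$ map $g$ sending each node of $U_{e,y}$ of rank $\eta$ into $V^\eta$. Then $(y,g)$ is a branch of $T(e,w)$, and (2) proves the claim.

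By $\Borel$-selection, a code for a solution of $X_{T(e,w)}$ can be chosen as a Borel function of $w$. This gives a Borel solution of $X^e$.\end{pf}

A template is a {\em core} if all its endomorphisms are automorphisms. Each template is homomorphically equivalent to a core. Passing to this core changes neither $\CSP(\D)$ nor the depth nor singleton-solvability, because a homomorphism between templates sends multisolutions to multisolutions and singletons to singletons. The only fact from universal algebra needed for Theorem 1.3 is the following.

\begin{thm} (Barto-Kozik, Kozik) Let $\D$ be a core which is not singleton-solvable. Then there are $B\subseteq D$, a nontrivial finite abelian group $G$, and a surjection $\theta:B\to G$ such that
$$\Sigma_\theta:=\{(a,b,c)\in B^3\mid\theta(a)+\theta(b)=\theta(c)\}$$
has a primitive positive definition from the relations of $\D$, the singletons and equality.\end{thm}

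Let us say how to read this in the literature. Consider the algebra of idempotent polymorphisms of $\D$. If its variety omits the unary and affine types, then $\D$ has bounded width [Ba-Ko], and singleton arc consistency solves its finite instances [Ko]. (Conventions about a variable repeated in a constraint do not matter, since we can split it using equality, which does not change the polymorphisms.) Otherwise, some quotient of a subalgebra is either a two-element algebra of projections or a nontrivial affine algebra, by [V] and [Sz]. In both cases the graph of an addition is invariant, and the invariant relations are primitive positive definable. See [Ba-Kr-W] for a survey.

The next result is essentially the theorem of [Gr-V]. We include a short proof, since we do not have to keep the instances locally countable.

\begin{lem} If $\D$ is not singleton-solvable, then $\CSP(\D)$ is $\pca$-complete.\end{lem}

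\begin{pf} We may assume that $\D$ is a core, and we apply Theorem 5.2. No coordinate is constant on $\Sigma_\theta$, and no two coordinates are always equal on it. So we can eliminate the equalities and the singletons from its definition by identifying variables. This gives a finite instance $Z$ containing a copy of $\D$, and three distinct variables outside this copy, such that $\Sigma_\theta$ is the set of triples of values taken at these variables by the solutions of $Z$ which are the identity on $D$.

Fix $c\in B$ with $\theta(c)\neq 0$. The instance $X_T$ contains a copy of $\D$, and variables $x(s,u)$ for $s\in\omega^{<\omega}$ and $u\subseteq\omega$. For each of the following equations we add a copy of $Z$, glued along $\D$ and along the three variables of the equation:
$$\begin{array}{ll}
x(s,u)+x(s,v)=x(s,u\cup v)&\mbox{if }u\cap v=\emptyset,\\
x(s,\emptyset)+x(s,\{n\})=x(sn,\omega)&\mbox{if }n\in\omega,\\
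x(s,\omega)+x(s,\omega)=x(s,\omega)&\mbox{if }s\notin T,\\
x(\emptyset,\emptyset)+c=x(\emptyset,\omega).&
\end{array}$$
This is a Borel family, and we check the assumptions of Lemma 5.1.

If $b\in[T]$, then we give to $x(s,u)$ the value $\theta(c)$ if $s\subseteq b$ and $b(|s|)\in u$, and $0$ otherwise. The equations hold in $G$. We lift these values to $B$, take the identity on $D$, and extend to the copies of $Z$ using a fixed finite table. This proves (2).

Now let $h$ be a Borel solution of $X_T$. As $\D$ is a core, we may assume that $h$ is the identity on $D$. Then $\mu_s(u):=\theta(h(x(s,u)))$ is Borel and finitely additive in $u$. Assume that $\mu_s$ vanishes on the singletons. Then it is invariant under finite changes, so it has a constant value $e$ on a comeager set. A generic partition of $\omega$ into three sets gives $e+e=e$, so that $e=0$. A generic partition into two sets then gives $\mu_s(\omega)=0$.

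So if $\mu_s(\omega)\neq 0$, then $s\in T$ and $\mu_{sn}(\omega)=\mu_s(\{n\})\neq 0$ for some $n$. As $\mu_\emptyset(\omega)\neq 0$, the tree $T$ has a branch. This proves (1).\end{pf}

\begin{pf}[Proof of Theorem 1.3] Assume first that the depth is finite. By Theorem 1.5, relativized, a code $e$ of a Borel instance is in $\CSP(\D)$ if and only if this instance has a $\Borel(e)$ solution. So $\CSP(\D)$ is $\ca$.

Assume now that the depth is infinite. By Lemma 5.3, we may assume that $\D$ is singleton-solvable. Corollary 2.5.(b) gives a Borel solution $\varphi$ of $\F_*$. We order $T\in{\rm Tr}$ with the Kleene-Brouwer ordering, and we set $X_T:=\F_T$. Putting the letter $D$ everywhere on the levels outside $T$, we view these instances as a Borel family on $\Pp(D)^{\omega^{<\omega}\times\omega}$.

If $T$ is well-founded, then $X_T$ has no Borel solution, by Theorem 4.1.

If $b\in[T]$, then $(b|n)_{n\in\omega}$ is a descending sequence. For $w\in\F_T$, let $w^b$ be the word obtained by interleaving the levels $w_{b|n}$, using a fixed bijection between $\omega$ and $\omega^2$. As $U(w_{b|n})\subseteq S(w_{b|(n+1)})$, we get $U(w^b)=S(w^b)$. Thus $w\mapsto w^b$ is a homomorphism from $\F_T$ into $\F_*$, and $w\mapsto\varphi(w^b)$ is a solution of $\F_T$ which is Borel in $(T,b,w)$. We conclude with Lemma 5.1.\end{pf}

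\begin{pf}[Proof of Theorem 1.4] (1) The two statements are incompatible, by Lemma 3.2. We may assume that $X$ is not empty, so that it is the image of a closed set $F\subseteq\omega^\omega$ under a continuous bijection. We pull the relations back to $F$, and apply Theorem 1.5, relativized, to the resulting instance on $\omega^\omega$. A Borel solution of this instance gives one for $X$. A continuous homomorphism from a test can be composed with a continuous retraction onto $F$, and then with the bijection.

(2) The existence of a Borel homomorphism between two Borel instances is a $\pca$ property of their codes. So if $\cal B$ existed, then the complement of $\CSP(\D)$ would be $\pca$. This contradicts Theorem 1.3.\end{pf}

\section{Complements on the depth}

\begin{pf}[Proof of Theorem 1.6] (1) If the depth $r$ is finite, then $\F_{r+1}$ has a Borel solution, by Corollary 2.5.(a). Theorem 4.1 gives the bound.

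By Corollary 2.5.(a) again, it remains to decide whether $\F_{r+1}$ has a solution depending only on the pattern, for $r:=2^{2^{|D|}}$. There are finitely many patterns. The proof of Lemma 2.4 shows that the tuples of patterns of the constraints already come from words of a computable bounded length. So this is a finite problem.

\medskip\noindent (2) Let $D:=\{0,1,\bot\}$, with the unary relations $\{\bot\}$ and $\{0,1\}$, and the ternary relation
$$Q(a,x,y)\ \Leftrightarrow\ x=y=\bot\ \vee\ \big(x,y\in\{0,1\}\ \wedge\ (a\neq\bot\vee x\neq y)\big).$$

\noindent $\bullet$ For $n\geq 3$, we define $f_n:D^n\to D$ as follows. Its value is $\bot$ if all the arguments are $\bot$. Otherwise it is the most frequent of the arguments different from $\bot$, a tie being broken in favor of the first of them. The map $f_n$ preserves the unary relations.

Let us check that it preserves $Q$. Let $(a_i,x_i,y_i)\in Q$ for $i<n$. The sequences $\vec x$ and $\vec y$ have their $\bot$'s at the same places. If $f_n(\vec a)=\bot$, then all the $a_i$'s are $\bot$, and $y_i=1-x_i$ at the other places. So $f_n(\vec x)$ and $f_n(\vec y)$ are both $\bot$ or are opposite. If $f_n(\vec a)\neq\bot$, then they are both $\bot$ or both in $\{0,1\}$, which is enough.

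The value of $f_n$ on a sequence with one $y$ and $n-1$ $x$'s is $x$ if $x\neq\bot$, and $y$ otherwise. So $f_3$ and $f_4$ are weak near-unanimity polymorphisms with $f_3(y,x,x)=f_4(y,x,x,x)$. This implies bounded width, by [Ko-Kr-V-W] and [Ba-Ko].

\medskip\noindent $\bullet$ Let $n\geq 1$, and let $Y$ be the instance with variables $x_0,\ldots ,x_n$ and constraints $x_0\in\{\bot\}$, $x_n\in\{0,1\}$, and $Q(x_j,x_{j+1},x_{j+1})$ for $j<n$. It has no solution, since the value $\bot$ propagates from $x_0$ to $x_n$. For $t<n$ and $\varepsilon\in 2$, we define a multisolution by
$$P_{t,\varepsilon}(x_j):=\left\{\begin{array}{ll}
\{\bot\}&\mbox{if }j\leq t,\\
\{0,1\}&\mbox{if }j=t+1,\\
\{\varepsilon\}&\mbox{if }j\geq t+2.
\end{array}\right.$$
If $t\geq 1$, then each value allowed by $P_{t,\varepsilon}$ at some variable is the only value there of one of $P_{t,\varepsilon}$, $P_{t-1,0}$, $P_{t-1,1}$. By induction on $s$, we get $P_{t,\varepsilon}\subseteq A_s$ whenever $s\leq t$. So $Y$ survives $n-1$ rounds, and the depth is infinite.\end{pf}

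\noindent{\bf Remark.} Any template on $\{0,1\}$ whose relations are at most binary has depth at most one. Indeed, assume that $Y$ survives one round, and enumerate its multisolutions. Give to each variable $y$ the value $a$ such that $\{a\}$ is the first singleton taken at $y$ in this enumeration. Consider a binary constraint, and the first multisolution which is a singleton at one of its variables. At the other variable it is either a singleton or $\{0,1\}$, and in both cases the constraint is satisfied. Thus the positive results on $2$-colorings [C-M-S-V] and on $2$-SAT [Th] correspond to depth one. For $2$-colorings, [C-M-S-V] obtains a single test, while Theorem 1.4 gives a family of them.

\section{References}

\noindent [Ba-Ko]\ \ L. Barto and M. Kozik, Constraint satisfaction problems solvable by local consistency methods, {\it J. ACM} 61 (2014), Art. 3

\noindent [Ba-Kr-W]\ \ L. Barto, A. Krokhin and R. Willard, Polymorphisms, and how to use them, {\it Dagstuhl Follow-Ups} 7 (2017), 1-44

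\noindent [Bo-C]\ \ M. Bodirsky and H. Chen, Peek arc consistency, {\it Theoret. Comput. Sci.} 411 (2010), 445-453

\noindent [Bu]\ \ A. Bulatov, A dichotomy theorem for nonuniform CSPs, {\it Proc. FOCS} (2017), 319-330

\noindent [C-D-G]\ \ H. Chen, V. Dalmau and B. Gru\ss ien, Arc consistency and friends, {\it J. Logic Comput.} 23 (2013), 87-108

\noindent [C-M-S-V]\ \ R. Carroy, B. D. Miller, D. Schrittesser and Z. Vidny\'anszky, Minimal definable graphs of definable chromatic number at least three, {\it Forum Math. Sigma} 9 (2021), e7

\noindent [F-V]\ \ T. Feder and M. Y. Vardi, The computational structure of monotone monadic SNP and constraint satisfaction, {\it SIAM J. Comput.} 28 (1998), 57-104

\noindent [G-R]\ \ R. L. Graham and B. L. Rothschild, Ramsey's theorem for $n$-parameter sets, {\it Trans. Amer. Math. Soc.} 159 (1971), 257-292

\noindent [Gr-V]\ \ J. Greb\'\i k and Z. Vidny\'anszky, Complexity of linear equations and infinite gadgets, {\it preprint} (2025, see arXiv)

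\noindent [K]\ \ A. S. Kechris, {\it Classical Descriptive Set Theory}, Springer-Verlag, 1995

\noindent [K-S-T]\ \ A. S. Kechris, S. Solecki and S. Todor\v cevi\'c, Borel chromatic numbers, {\it Adv. Math.} 141 (1999), 1-44

\noindent [Ko]\ \ M. Kozik, Solving CSPs using weak local consistency, {\it SIAM J. Comput.} 50 (2021), 1263-1286

\noindent [Ko-Kr-V-W]\ \ M. Kozik, A. Krokhin, M. Valeriote and R. Willard, Characterizations of several Maltsev conditions, {\it Algebra Universalis} 73 (2015), 205-224

\noindent [L]\ \ D. Lecomte, Potential Wadge classes, {\it Mem. Amer. Math. Soc.} 221 (2013) (we use the numbering of the 2010 arXiv version)

\noindent [M]\ \ Y. N. Moschovakis, {\it Descriptive set theory}, North-Holland, 1980

\noindent [Sz]\ \ \'A. Szendrei, A survey on strictly simple algebras and minimal varieties, {\it Universal algebra and quasigroup theory}, Heldermann (1992), 209-239

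\noindent [Th]\ \ R. Thornton, An algebraic approach to Borel CSPs, {\it preprint} (2022, see arXiv)

\noindent [To-V]\ \ S. Todor\v cevi\'c and Z. Vidny\'anszky, A complexity problem for Borel graphs, {\it Invent. Math.} 226 (2021), 225-249

\noindent [V]\ \ M. Valeriote, A subalgebra intersection property for congruence distributive varieties, {\it Canad. J. Math.} 61 (2009), 451-464

\noindent [Z1]\ \ D. Zhuk, A proof of the CSP dichotomy conjecture, {\it J. ACM} 67 (2020), Art. 30

\noindent [Z2]\ \ D. Zhuk, Singleton algorithms for the constraint satisfaction problem, {\it preprint} (2025, see arXiv)

\end{document}
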